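\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\eps}{\varepsilon}

\title{\textsf{From Bohr-Sommerfeld conditions to global integrability\\
for analytic wells with two degrees of freedom}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H$ be a real analytic Hamiltonian with two degrees of freedom and a
single non-resonant well. We prove that if its Birkhoff normal form
converges and continues, up to an energy $E_0\leq\infty$, as a function
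satisfying twist conditions, then $H$ is Liouville integrable on the whole
of $\{H<E_0\}$. It has global continuous action variables, which are
analytic on a dense open set, a smooth first integral independent of $H$
on a dense open set, and zero topological entropy. No convexity, symmetry
or closeness to an integrable system is assumed.

It follows that integrability can be heard. If the lowest eigenvalues of a
semi-classical operator with such a well obey the Bohr-Sommerfeld
conditions of a twist system, then its classical dynamics is integrable at
every energy up to $E_0$.
\end{abstract}

\section{Introduction}

The Bohr-Sommerfeld conditions express the eigenvalues of a quantum
integrable system through its classical actions. Their extension to
focus-focus singularities by V\~u Ng\d oc \cite{san} led to an inverse
theory, and toric and simple semitoric systems are now known to be
determined by their joint spectrum \cite{cpv,lv}. In these results the
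commuting operators are given in advance. A question that comes earlier is
whether the spectrum of one Hamiltonian can show that a second integral
exists at all. In full generality it cannot: Schueth \cite{schueth} found
isospectral manifolds of which only one has an integrable geodesic flow.

At the bottom of a non-resonant well, the eigenvalues determine the
Birkhoff normal form \cite{sjostrand,gpu}. However, this is a formal
series attached to one point, which exists whether or not the system is
integrable. It diverges in general \cite{pm,krikorian}. Krikorian
\cite[Questions B and C]{krikorian} asks what its convergence says about
the dynamics, and whether a convergent non-degenerate normal form forces
analytic integrability near the equilibrium. Positive results include the
case of a linear Diophantine normal form \cite{russmann}, a special
quadratic case \cite{ls}, and Krikorian's estimate of the measure left
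between invariant curves. They all concern a small neighborhood of the
point or torus where the normal form is computed.

Our main result (theorem \ref{theo:main}) is global. With two degrees of
freedom, an analytic well is integrable \emph{as far as its normal form can
be continued} as a twist function. The spectral consequence is theorem
\ref{theo:spectral}. For instance, an analytic single well whose low-lying
eigenvalues have the same expansions as those of two uncoupled non-resonant
quartic oscillators is integrable at all energies.

The proof follows periodic orbits. Along a Lyapunov family issued from the
minimum, a resonant term would create a pole in the normal form, and we
show that such poles cannot cancel. Hence a whole torus of periodic orbits
is born at each resonance. We then continue these tori to all energies and
prove that they fill the phase space densely. Poles in an action variable
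were used by Fayad \cite{fayad} to construct divergent normal forms.
Analytic continuation of periodic tori appears, for twist maps, in the work
of Arnaud, Massetti and Sorrentino \cite{ams} and of Fierobe and Sorrentino
\cite{fs}. There the tori are Lipschitz graphs, which gives compactness.
Our tori are not graphs, and proposition \ref{prop:continuation} replaces
that argument. The last step is a Newton scheme in which the resonant terms
are divisible by the small divisors, an idea found in \cite{ito,llave}.

Liouville integrability is understood here with independence on a dense
open set. We do not prove that this set has full measure, nor that the
action variables are analytic everywhere.

Section \ref{sec:wells} gives the definitions and the statement. Periodic
tori are continued in section \ref{sec:tori} and constructed in section
\ref{sec:lyapunov}. Section \ref{sec:global} completes the proof, and
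section \ref{sec:spectrum} deals with the spectrum.

\section{Classical wells}
\label{sec:wells}

\subsection{Definitions}

\begin{defi}
A \emph{well} of depth $E_0\in(0,\infty]$ is a real analytic symplectic
$4$-manifold $(M,\omega)$ with a proper analytic function $H:M\to[0,E_0)$
whose only critical point is a non-degenerate minimum $o$, with $H(o)=0$.
It is \emph{non-resonant} if the two frequencies at $o$ have an irrational
ratio.
\end{defi}

Thus $M$ is diffeomorphic to $\R^4$, and $M_E=H^{-1}(E)$ is a $3$-sphere
for $E>0$. We denote its Liouville measure by $\vol$. We fix a primitive
$\lambda$ of $\omega$. The \emph{action} of a loop is the integral of
$\lambda$ along it.

\begin{defi}
Let $\Delta\ni0$ be a connected, relatively open subset of $[0,\infty)^2$.
Let $f$ be analytic near $\Delta$, with $f(0)=0$, $\partial_1f>0$,
$\partial_2f>0$, and with $f:\Delta\to[0,E_0)$ proper. Put
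$\nu=\partial_2f/\partial_1f$. We call $f$ a \emph{twist function} if
$\nu(0)$ is irrational and
\begin{itemize}
\item[(T1)] $df\wedge d\nu\neq0$ on $\Delta\setminus\{0\}$;
\item[(T2)] $\partial_j\nu\neq0$ on the open half-axis of the variable
$I_j$, for $j=1,2$.
\end{itemize}
\end{defi}

Condition (T1) is the usual iso-energetic non-degeneracy. The \emph{model}
is the Hamiltonian $f(I_1,I_2)$ in $\R^4$, with $I_j=(x_j^2+\xi_j^2)/2$.
Each $\Delta_E=f^{-1}(E)$, $E>0$, is an arc joining the two axes, along
which $I_2$ and $\nu$ are strictly monotone. We write $(a(E),0)$ for its
end on the first axis, and $\nu(E,u)$ for the value of $\nu$ at its point
with $I_2=u$. For $c\in\Delta_E$, we denote by $v(c)$ the Liouville volume
of $\{f=E,\ I_2\leq c_2\}$ in the model, and by $\bar v(E)$ that of
$\{f=E\}$.

The level curves of $\nu$ with rational value are called \emph{resonant
curves}, and we orient them by increasing $f$. By (T1) and (T2), on each
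half-axis they either all enter $\Delta$ or all leave it. In the first case
the axis is a \emph{source}. Since $\nu(0)$ is irrational, every resonant
curve enters through a source. An interior point of $\Delta$ is
\emph{admissible} if it lies on a resonant curve that enters through the
first axis with $2\nu\notin\Z$, or through the second with
$2/\nu\notin\Z$. This excludes finitely many resonant points on each
$\Delta_E$, so admissible points are dense in $\Delta_E$.

\subsection{Known results}
\label{sec:known}

We use the following classical facts. For the first four, see \cite{sm}.
\begin{itemize}
\item A non-resonant well has a \emph{Birkhoff normal form}. This is a
formal series in $(I_1,I_2)$, unique up to their order, which agrees with
$H$ to any prescribed order in a suitable analytic Darboux chart at $o$.
\item An elliptic periodic orbit with multipliers $\neq\pm1$ lies on an
analytic cylinder of such orbits. There are analytic \emph{Floquet
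coordinates} $(\theta_1,I_1,z)$, with $z=\sqrt{I_2}e^{i\theta_2}$ and
$\omega=\sum dI_j\wedge d\theta_j$, in which
$H=g_0(I_1)+g_1(I_1)I_2+O(|z|^3)$ and the orbits on $z=0$ have action
$2\pi I_1$. The framing of the orbits can be chosen freely.
\item An area preserving germ of the plane with an eigenvalue $\mu$ that is
not a root of unity has a unique complex formal normal form
\[ (\zeta,\eta)\mapsto\bigl(L(\zeta\eta)\zeta,\ \eta/L(\zeta\eta)\bigr),
\qquad L(0)=\mu,\qquad d\zeta\wedge d\eta=dz\wedge d\bar z. \]
The coefficients of $L$ are rational in $\mu$ and the Taylor coefficients
of the germ. They are therefore meromorphic in analytic one-parameter
families with $\mu$ analytic and non-constant. If the real normal form is
$z\mapsto e^{2\pi i\tau(|z|^2)}z$, then $L(w)$ is $e^{2\pi i\tau(w)}$ or
$e^{-2\pi i\tau(-w)}$, according to the choice of $\mu$.
\item (Moser.) A non-resonant elliptic fixed point with non-zero twist is
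surrounded by arbitrarily small invariant circles with irrational rotation
number. A circle of fixed points with non-zero twist is accumulated on both
sides by such circles, locally uniformly in parameters.
\item (Birkhoff, see \cite{herman}.) The essential invariant circles of an
area preserving monotone twist map of a compact annulus are uniformly
Lipschitz graphs.
\item (Katok \cite{katok}, and \cite{ly} for flows.) A smooth flow without
rest points on a closed $3$-manifold, with positive topological entropy,
has a hyperbolic periodic orbit with a transverse homoclinic orbit.
\end{itemize}
We also use that a one-dimensional semi-analytic set is, near any point, a
finite union of half-branches with Puiseux parameterizations.

\subsection{The global integrability theorem}

\begin{theo}
\label{theo:main}
Let $(M,H)$ be a non-resonant well of depth $E_0$ whose Birkhoff normal
form is the Taylor series of a twist function $f:\Delta\to[0,E_0)$.
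\begin{enumerate}
\item There is a continuous map $I:M\to\Delta$, invariant under the flow,
such that $H=f\circ I$. It sends the symplectic volume to
$(2\pi)^2dI_1dI_2$.
\item There is an open set $\Omega\subset\Delta$, containing all admissible
points, over which $I$ is an analytic fibration by Lagrangian tori with
action variables $I_1,I_2$. The set $I^{-1}(\Omega)$ is dense in every
$M_E$, $E>0$.
\item There is $F\in C^\infty(M)$ with $\{H,F\}=0$ and $dH\wedge dF\neq0$
on a dense open subset of $M$.
\item The flow has zero topological entropy on every $M_E$.
\end{enumerate}
\end{theo}

The hypotheses of this theorem are in force until section
\ref{sec:spectrum}. We begin with a simple consequence. In a Darboux chart
at $o$, the function
\begin{equation}
\label{equ:scale}
H_\eps(Z)=\eps^{-2}H(\eps Z)
\end{equation}
is analytic in $\eps$ near $0$, and so is the volume of $\{H_\eps=1\}$.
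Birkhoff charts of arbitrary order show that this volume differs from that
of the model by $O(\eps^\infty)$. The two are therefore equal, and by
analytic continuation
\begin{equation}
\label{equ:total}
\vol(M_E)=\bar v(E),\qquad 0<E<E_0.
\end{equation}

\section{Families of periodic tori}
\label{sec:tori}

\subsection{Local structure}

\begin{defi}
A \emph{twist family} over an open interval $J$ is an analytic family of
embedded invariant tori $\Lambda_E\subset M_E$, $E\in J$, such that all
orbits in $\Lambda_E$ are closed, with the same minimal period $T(E)$
analytic in $E$, and none has the identity as its linearized Poincar\'e
map.
\end{defi}

Let $\Sigma=\bigcup_E\Lambda_E$, and let $\Psi$ be the flow at time $T(H)$.
This map is symplectic and fixes the hypersurface $\Sigma$ pointwise. Along
$\Sigma$ its differential is thus a transvection:
\begin{equation}
\label{equ:Y}
D\Psi=\Id+\epsilon\,\omega(Y,\cdot)\,Y,\qquad\epsilon=\pm1 .
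\end{equation}
The vector field $Y$ is defined up to sign and is invariant under the flow.
It is $\omega$-orthogonal to $\Sigma$, hence tangent to the Lagrangian tori
$\Lambda_E$. It is transverse to the orbits, since the linearized
Poincar\'e maps are not trivial. We denote by $\ell(E)$ the time that $Y$
takes to go once around the circle of orbits of $\Lambda_E$. In the model,
each resonant curve gives a twist family over the interior of $\Delta$, by
(T1).

\begin{lemm}
\label{lem:isolated}
Let $A\subset H^{-1}(J)$ be a connected set of periodic points on which a
period can be chosen continuously. If $A$ meets $\Sigma$, then
$A\subset\Sigma$.
\end{lemm}
\begin{proof}
Let $\Phi_E$ be the Poincar\'e map at a point of $\Sigma$. For every
$k\geq1$, $D\Phi_E^k-\Id$ has rank one there. So the nearby fixed points of
$\Phi_E^k$ lie on a single smooth arc for each $E$, which must be the trace
of $\Lambda_E$. Hence $A\cap\Sigma$ is open and closed in $A$.
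\end{proof}

In particular, two twist families are either disjoint or equal over their
common interval.

\begin{lemm}
\label{lem:nf}
Let $E_1\in J$ and $N\geq3$. Near $\Lambda_{E_1}$ there are analytic
coordinates $(x,t,y,E)$, with $x,t\in\R/2\pi\Z$ and $\Sigma=\{y=0\}$, in
which the orbits in $M_E$ are those of a time-periodic Hamiltonian
\[ K(x,y,t,E)=g(y,E)+O(y^N),\qquad g_y(0,E)=0,\quad g_{yy}(0,E)\neq0 . \]
\end{lemm}
\begin{proof}
Near $\Lambda_{E_1}$ the orbits make $\Sigma$ a trivial circle bundle.
Extend an angle $t$ along them to a neighborhood. On the surfaces of
constant $(t,E)$ take Darboux coordinates $(x,y)$, with $y=0$ on $\Sigma$
and $x$ constant on its orbits. The motion is then given by some
$K=O(y^2)$. Averaging with generators $y^j\chi_j(x,t,E)$, $2\leq j<N$,
gives $K=\pm y^2A(x,y,E)+O(y^N)$. We can take $A>0$, because the linearized
Poincar\'e maps are not trivial. Finally, pass to action-angle coordinates
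for the submersion $y\sqrt A$.
\end{proof}

By Moser's theorem, $\Lambda_E$ therefore lies in arbitrarily thin
invariant \emph{layers} of $M_E$, bounded by two tori without periodic
orbits. A periodic torus that meets a layer is contained in it.

\subsection{Continuation in the energy}

Each $\Lambda_E$ separates $M_E$. Let $V_E$ be the closure of one side,
chosen continuously. The next result says that a twist family can only end
if one of three numerical invariants degenerates.

\begin{prop}
\label{prop:continuation}
Let $E_1\in(0,E_0)$ be an endpoint of $J$. Suppose that $T$, $\ell$ and
$\vol(V_E)$ extend analytically across $E_1$, with $T>0$, $\ell>0$ and
$0<\vol(V_E)<\bar v(E)$ at $E_1$. Then the twist family extends across
$E_1$.
\end{prop}

\begin{proof}
\emph{A limit curve.} The map $\Psi$ is defined and analytic near
$M_{E_1}$. Let $x_E(s)$ be an integral curve of $Y$ in $\Lambda_E$. In a
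smooth global chart, \eqref{equ:Y} reads $x_E'\otimes x_E'=B(x_E)$, where
$B$ is a smooth matrix-valued function near $M_{E_1}$. This bounds
$|x_E'|$. Differentiating gives $|x_E'||x_E''|\leq C|x_E'|$, which bounds
$|x_E''|$. So along a sequence $E^j\to E_1$ the curves converge, locally in
$C^1$, to a curve $x:\R\to M_{E_1}$. The points $x(s)$ and $x(s+\ell)$, with
$\ell=\ell(E_1)$, lie on the same orbit. The tori $\Lambda_{E^j}$ converge
to the union $\Lambda$ of the orbits meeting $x$.

Take a small section at a point of $x$, and let $\Phi_E$ be the return map
at time close to $T(E_1)$. Write $\Phi=\Phi_{E_1}$, and let $\bar x$ be the
projection of $x$ to the section along the flow. It consists of fixed
points of $\Phi$, and
\begin{equation}
\label{equ:shear}
D\Phi(\bar x)=\Id+\epsilon\,\omega(\bar x',\cdot)\,\bar x' .
\end{equation}
Call $s$ \emph{regular} if $\bar x'(s)\neq0$. The regular set is open and
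$\ell$-periodic. It is not empty, for otherwise $\Lambda$ would be a single
orbit, and the volume of one side of $\Lambda_{E^j}$ would tend to zero.

\emph{Regular parameters.} At a regular parameter, one component of
$\Phi_E-\mathrm{id}$ has a non-zero differential. Its zero set is an arc
$\Gamma_E$, analytic in $E$, which contains all nearby fixed points. For
large $j$ the trace of $\Lambda_{E^j}$ on the section is a non-empty closed
one-dimensional submanifold of $\Gamma_{E^j}$, so it is equal to
$\Gamma_{E^j}$. This has two consequences.
\begin{itemize}
\item[(a)] By analyticity, for all $E$ near $E_1$ the arc $\Gamma_E$
consists of fixed points with return time $T(E)$.
\item[(b)] If $s,s'$ are regular and $x(s),x(s')$ lie on the same orbit,
then $s'-s\in\ell\Z$. Indeed $x_{E^j}(s')$ then lies on the orbit of
$x_{E^j}(s+o(1))$.
\end{itemize}

\emph{Every parameter is regular.} If not, let $s_0$ be the right end of a
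maximal regular interval. Take the section at $x(s_0)$, with Darboux
coordinates $z$ centered there. Then $D\Phi(0)=\Id$, but $\Phi$ is not the
identity. Its fixed set near $0$ consists of $0$ and finitely many
half-branches. On each of them $D\Phi-\Id$ vanishes everywhere or nowhere.

The curve $\bar x$ reaches $0$ along a half-branch $b$, and stays at $0$ on
a maximal interval $[s_0,s_1]$, which is bounded by periodicity. By
\eqref{equ:shear} it then leaves along a half-branch $b'$, on which its
speed does not vanish. We have $b'\neq b$. Otherwise the same points would
be visited at regular times $s<s_0$ and $s'>s_1$, with $s'-s$ ranging over
an interval, contrary to (b).

Let $G$ be the analytic generating function defined by
\[ \Phi(z)-z=\mathcal J\nabla G\Bigl(\frac{z+\Phi(z)}2\Bigr),\qquad
G(0)=0, \]
where $\mathcal J$ is the standard symplectic matrix. Its critical points
are the fixed points of $\Phi$. At those where $(D\Phi-\Id)^2=0$, one has
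$\mathcal J\Hess G=D\Phi-\Id$. By \eqref{equ:shear}, the Hessian is
semi-definite with one and the same sign on $b\cup b'$, and its norm is
$|\bar x'|^2$. Moreover,
\begin{equation}
\label{equ:notflat}
\Hess G\ \text{ is not }\ O(|z|^2)\ \text{ along } b,
\end{equation}
since a curve with $|\bar x'|\leq C|\bar x|$ cannot reach $0$ in finite
time. Hence $G$ vanishes at $0$ to order exactly three.

Let $w,w'$ be the irreducible analytic germs vanishing on $b,b'$. As $G$
and $\nabla G$ vanish on these half-branches, both $w^2$ and $w'^2$ divide
$G$. Since $G$ has order three, $w$ has order one and $w'=w$ up to a unit.
So $b$ and $b'$ are the two halves of the smooth curve $w=0$. Write
$G=w^2G_1$. On this curve $\Hess G=2G_1\,dw^2$, so $G_1$ vanishes at $0$
without changing sign. Thus $G_1=O(|z|^2)$ on the curve, which contradicts
\eqref{equ:notflat}.

\emph{Conclusion.} By (a), the fixed set of $\Psi$ near $\Lambda$ is an
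analytic hypersurface transverse to $M_{E_1}$, and $\Lambda$ is a compact
component of its intersection with $M_{E_1}$. We obtain an analytic family
of closed surfaces for $E$ near $E_1$. It contains the $\Lambda_{E^j}$, so
it extends the given family by lemma \ref{lem:isolated}. The linearized
Poincar\'e maps are not trivial, by regularity. Finally, suppose that an
orbit of $\Lambda$ has period $T/k$ with $k>1$. The corresponding return
map acts with finite order on the arcs $\Gamma_E$, so it has a fixed point
for all nearby $E$. This contradicts the minimality of $T(E)$ for $E\in J$.
\end{proof}

\section{Resonances along the Lyapunov families}
\label{sec:lyapunov}

We work near the first axis; the second is treated in the same way. Besides
$f$ we shall need the reflected function
\[ f^-(I_1,I_2)=f(I_1,-I_2), \]
defined near that axis. It also satisfies $\partial_1f^->0$, (T1) and (T2)
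there. In the next two paragraphs $g$ stands for $f$ or $f^-$, and $\nu$
for $\partial_2g/\partial_1g$.

\begin{defi}
A continuous family of simple periodic orbits $\gamma(E)\subset M_E$ is
\emph{modeled on} $g$ if $\gamma(E)$ has action $2\pi a(E)$ and if,
whenever $\nu(E,0)$ is irrational, its Poincar\'e map has the formal normal
form $z\mapsto e^{2\pi i\nu(E,|z|^2)}z$.
\end{defi}

Let $\gamma$ be such a family near an energy $E_1$ at which
$\nu(E_1,0)=p/q$, in lowest terms, with $q\geq3$. Put $a_1=a(E_1)$. We use
the framing in which the rotation number of $\gamma(E)$ is $\nu(E,0)$.

\subsection{Vanishing of the resonant terms}

\begin{lemm}
\label{lem:poles}
For every $N$ there are Floquet coordinates near $\gamma(E_1)$ in which
$H=g(I)+O(|z|^N)$.
\end{lemm}
\begin{proof}
For $N=3$ any Floquet coordinates with the chosen framing will do. Suppose
$H=g+R$ with $R=O(|z|^N)$, $N\geq3$. Write $R=\sum R_k(I)e^{ik\cdot\theta}$,
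and let $c_k(I_1)I_2^{N/2}$ be the part of $R_k$ of degree $N$ in $z$. It
vanishes unless $|k_2|\leq N$.

For $I_1\neq a_1$ close to $a_1$ there is no resonance of bounded order, by
(T2). There we can normalize $H$, and second order perturbation theory
gives the normal form
\[ g+R_0-\frac12\sum_{k\neq0}k\cdot\partial_I
\Bigl(\frac{|R_k|^2}{k\cdot\nabla g}\Bigr)+O(|z|^{2N-1}), \]
to be read as a Taylor expansion in $z$. Indeed the terms cubic in $R$ have
degree at least $3N-4\geq2N-1$. A normal form is determined by the action
of $\gamma(E)$ and the invariants of its Poincar\'e map, since its level
curves are $I_1=a(E)-\int_0^{I_2}\nu(E,u)\,du$. So this one agrees with
$g$.

In degree $N$ we find $c_0=0$. In degree $2N-2$ we find that
\begin{equation}
\label{equ:pole}
\frac N2\sum_{k\neq0}\frac{k_2\,|c_k(I_1)|^2}{k\cdot\nabla g(I_1,0)}
\end{equation}
is the coefficient of $I_2^{N-1}$ in $R_0$. It is therefore bounded as
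$I_1\to a_1$. The terms with $qk_1+pk_2\neq0$ have a bounded sum. The
others add up to
\[ \frac N2\cdot\frac{1}{(\nu-p/q)\,\partial_1g}
\sum_{k\neq0,\ qk_1+pk_2=0}|c_k(I_1)|^2 , \]
in which no cancellation is possible. So every resonant $c_k$ vanishes at
$a_1$. By (T2), $\nu-p/q$ has a simple zero there. Hence
\[ \chi=\sum_{k\neq0}\frac{c_k(I_1)I_2^{N/2}e^{ik\cdot\theta}}
{i\,k\cdot\nabla g(I_1,0)} \]
is analytic near $\gamma(E_1)$, and its flow removes the terms of degree
$N$.
\end{proof}

\subsection{Birth of the periodic tori}

Let $c(E)$ be the point of energy $E$ on the resonant curve of $g$ through
$(a_1,0)$. By (T1) and (T2), its second coordinate $c_2(E)$ has a simple
zero at $E_1$.

\begin{prop}
\label{prop:birth}
For $E$ near $E_1$ with $c_2(E)>0$, there is a twist family $\Lambda_E$
bounding tubular neighborhoods $V_E$ of $\gamma(E)$, which shrink to
$\gamma(E_1)$ as $E\to E_1$. The numbers $T$, $\ell$, $\vol(V_E)$, and the
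actions of the closed orbits, the longitude and the meridian, are those of
the torus $I=c(E)$ of the Hamiltonian $g(I)$.
\end{prop}
\begin{proof}
Let $\phi_E$ be the Poincar\'e map in the coordinates of lemma
\ref{lem:poles} with $N=4$. Put $E=E_1\pm\rho^2$, on the side where
$c_2>0$, and
\[ G_\rho(Z)=\rho^{-3}\bigl(\phi_E^q(\rho Z)-\rho Z\bigr). \]
This is analytic in $(\rho,Z)$, including at $\rho=0$, where
$G_0(Z)=i\kappa(|Z|^2-\beta)Z$ with $\kappa\neq0$ real and $\beta>0$. By
the implicit function theorem, the angular component of $G_\rho$ vanishes
transversally on a circle $C_\rho$ close to $|Z|^2=\beta$, which depends
analytically on $\rho$.

In the coordinates of order $N$, the $q$-th iterate of the Poincar\'e map
moves the points of the circle $|z|^2=c_2(E)$ by $O(\rho^N)$. The two
Poincar\'e maps are conjugate by an analytic family of maps $z+O(|z|^2)$.
So $G_\rho=O(\rho^{N-3})$ on a curve that is $C^1$-close to $C_0$. By
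transversality this curve is $O(\rho^{N-3})$-close to $C_\rho$, and hence
$G_\rho=O(\rho^{N-3})$ on $C_\rho$. As $N$ is arbitrary and everything is
analytic in $\rho$, $G_\rho$ vanishes on $C_\rho$.

The circle $\rho C_\rho$ is thus the whole fixed set of $\phi_E^q$ in an
annulus around it, so $\phi_E$ preserves it. Its points have minimal period
$q$, because in the variable $Z$ the map $\phi_E$ is close to the rotation
by $2\pi p/q$. Let $\Lambda_E$ be its suspension. The action of the closed
orbits is constant on $\Lambda_E$, and so is its derivative in $E$, which
is the period. Since $D\phi_E^q-\Id=\rho^2DG_\rho\neq0$, we have a twist
family.

All the numbers in the statement are analytic in $\rho$ at $0$. For $\ell$,
note that in the variable $Z$ the field $Y$ is given by
$\epsilon\,\omega(Y,\cdot)Y=DG_\rho$, and that $DG_0\neq0$ on $C_0$.
Computing these numbers in the coordinates of order $N$, for every $N$, we
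see that they differ from their values for $g(I)$ by $O(\rho^\infty)$. They
are therefore equal to these values.
\end{proof}

These identities persist under analytic continuation in $E$. By proposition
\ref{prop:continuation} and \eqref{equ:total}, when $g=f$ \emph{the family
extends along the whole resonant curve}, as long as the curve stays in the
interior of $\Delta$. When $g=f^-$, it extends as long as the curve stays
near the axis with $c_2>0$.

\subsection{The global Lyapunov family}

Assume that the first axis is a source, and that a family $\gamma(E)$,
$0<E<E_*$, is modeled on $f$. Let $c$ be an admissible point whose curve
enters through that axis below $E_*$. We have obtained a torus
$\Lambda_c\subset M_{f(c)}$ bounding a solid torus $V_c$ of volume $v(c)$,
which moves by an isotopy along the curve.

\begin{lemm}
\label{lem:nested}
Let $c$ be as above, with $E=f(c)\leq E_*$. For admissible $c'\in\Delta_E$
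with $c_2'<c_2$, $V_{c'}$ lies in the interior of $V_c$, and the union of
these tori $\Lambda_{c'}$ is dense in $V_c$. If $E<E_*$, then $\gamma(E)$
lies in the interior of $V_c$ and generates its first homology.
\end{lemm}
\begin{proof}
The last assertion holds at the birth of the torus. It persists because
$\gamma$ never meets the torus: otherwise it would stay on it by lemma
\ref{lem:isolated}, and its multipliers would be constantly equal to $1$.

The curve of $c'$ enters later than that of $c$. Its solid torus is born
around $\gamma$, hence inside the other one, and it stays inside by lemma
\ref{lem:isolated}. Finally, the volumes $v(c')$ are dense in $(0,v(c))$. A
connected open subset of $V_c$ missing every $\Lambda_{c'}$ is inside or
outside each $V_{c'}$, so it has zero volume and is empty.
\end{proof}

\begin{prop}
\label{prop:lyapunov}
If the first axis is a source, the Lyapunov family issued from $o$ along it
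extends to a family $\gamma(E)$, $0<E<E_0$, modeled on $f$. Its rotation
number in the Seifert framing of $M_E$ is $\nu(E,0)$.
\end{prop}
\begin{proof}
Consider \eqref{equ:scale}. The orbit $I_2=0$ of $\{H_0=1\}$ is
non-resonant, so it continues analytically in $\eps$ and gives
$\gamma(\eps^2)$. Its action and each Birkhoff invariant of its Poincar\'e
map are analytic in $\eps$ near $0$. They differ from those of the model by
$O(\eps^\infty)$, hence agree with them. By meromorphic continuation,
$\gamma$ is modeled on $f$ for small $E$.

Suppose that $\gamma$ is defined and modeled on $f$ for $E<E_*$, with
$E_*<E_0$. We must extend it past $E_*$, where the multipliers may be
$\pm1$. Let $\sigma(u)$ be the value of $I\cdot\nabla f$ at the point with
$f=E_*$ and $I_2=u$, for small $u$ of either sign. A direct computation
gives $\sigma'(0)=I_1\,\partial_1f\,\partial_1\nu$, which is not zero by
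(T2). Fix an admissible $c\in\Delta_{E_*}$ close to the axis, such that
$\sigma$ is strictly monotone on $[-c_2,c_2]$. Let $V(E)$, for $E$ near
$E_*$, be the solid tori along the curve of $c$.

The periods $2\pi a'(E)$ converge, so along a sequence $E\to E_*$ the orbits
$\gamma(E)$ tend to a closed orbit $\gamma_*$. By lemma \ref{lem:nested},
$\gamma_*$ lies in the interior of $V(E_*)$ and generates its homology. In
particular it is simple. The non-degenerate fixed points of its Poincar\'e
maps $\phi_E$, $E<E_*$, form a one-dimensional semi-analytic set. One of
its half-branches contains a subsequence of our orbits, hence contains
$\gamma(E)$ for all $E<E_*$ close to $E_*$. It is the part $s<0$ of an
injective analytic arc of fixed points
\[ s\mapsto\bigl(z(s),\ E_*-(-s)^d\bigr). \]
The action and the trace of $D\phi_E$ are analytic in $s$, and the complex
Birkhoff invariants are meromorphic in $s$. By paragraph \ref{sec:known},
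the orbits with small $s>0$ are therefore modeled on $f$ or on $f^-$. It
remains to exclude two cases.

\emph{Suppose that $d$ is even.} At some energy $E<E_*$ we get a
non-resonant elliptic orbit with non-zero twist, distinct from $\gamma(E)$,
in the interior of $V(E)$. By Moser's theorem it has a thin invariant
tubular neighborhood $U$, disjoint from $\gamma(E)$ and $\partial V(E)$,
with no periodic orbit on $\partial U$. By density, $U$ contains some
$\Lambda_{c'}$. This torus separates $\gamma(E)$ from $\partial V(E)$,
which is absurd because $M_E\setminus U$ is connected.

\emph{Suppose that $d$ is odd and the new orbits are modeled on $f^-$.} The
resonant curves of $f^-$ enter $I_2>0$ as the energy decreases. Apply
proposition \ref{prop:birth} at an energy slightly above $E_*$, and continue
the family down to $E_*$. By lemma \ref{lem:isolated} we get a torus
$\Lambda'\subset V(E_*)$. On its orbits the mean action, that is the action
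divided by the period, equals $\sigma(-u)$ for some $u\in(0,c_2)$. By
density, arbitrarily thin layers around $\Lambda'$ contain tori
$\Lambda_{c'}$ with $0<c_2'<c_2$. Over each time interval of length equal
to the period of $\Lambda'$, their orbits stay close to a closed orbit of
$\Lambda'$. So their mean actions $\sigma(c_2')$ tend to $\sigma(-u)$. This
contradicts the monotonicity of $\sigma$.

Thus $\gamma$ extends up to $E_0$. Its rotation number in the Seifert
framing is continuous and congruent to $\nu(E,0)$ modulo $\Z$. The two
agree as $E\to0$, hence everywhere.
\end{proof}

By the last assertion, the longitude and the meridian of $\Lambda_c$ are
the two primitive cycles that bound on one side of $\Lambda_c$. We call
them the \emph{canonical cycles}. Their actions are $2\pi c_1$ and
$2\pi c_2$.

\section{Global action variables}
\label{sec:global}

\subsection{Geometry of the energy levels}

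We now have a torus $\Lambda_c$ for every admissible point. Exchanging the
indices if necessary, assume that the first axis is a source.

Suppose that the second axis is a source too, and let $\gamma_1,\gamma_2$
be the two Lyapunov families. Resonant curves then never leave $\Delta$. A
torus born on $\gamma_1$ at small energy separates $\gamma_1$ from
$\gamma_2$, and by lemma \ref{lem:isolated} it does so at all later
energies. Hence $\gamma_1(E)\neq\gamma_2(E)$ for every $E$. By the same
lemma, a solid torus born on one family never meets the other family.
Consequently two solid tori born on different families are disjoint when
the later one is born, and they remain so. When the curve of $c$ enters
through the second axis, we let $V_c$ denote the closure of the
\emph{complement} of its solid torus.

In all cases, using \eqref{equ:total}, we obtain for admissible
$c,c'\in\Delta_E$
\[ \partial V_c=\Lambda_c,\qquad\vol(V_c)=v(c),\qquad
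c_2'<c_2\ \Longrightarrow\ V_{c'}\subset\operatorname{int}V_c . \]
Put $I(o)=0$. For $m\in M_E$, let $I(m)$ be the point of $\Delta_E$ with
\[ I_2(m)=\inf\{c_2:\ c\in\Delta_E\text{ admissible},\ m\in V_c\}, \]
or the end of $\Delta_E$ on the second axis if this set is empty. Then $I$
is invariant, $H=f\circ I$, and $I=c$ on $\Lambda_c$.

The map $I$ is continuous. Indeed, if $c$ is admissible with $c_2>I_2(m)$,
then $m$ is interior to $V_c$. This persists when $m$ moves slightly and
$c$ follows it along its resonant curve. The case $c_2<I_2(m)$ is
symmetric, and admissible points are dense.

Since $v$ is continuous, $\vol\{m\in M_E:I_2(m)\leq c_2\}=v(c)$ for every
$c\in\Delta_E$. This proves the first point of theorem \ref{theo:main}. It
also shows that the fibers of $I$ have zero volume in $M_E$. As in lemma
\ref{lem:nested}, the tori $\Lambda_c$ are dense in $M_E$.

\subsection{Analyticity near the periodic tori}

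Fix an admissible point $c$, of energy $E_1$, and use the coordinates of
lemma \ref{lem:nf} near $\Lambda_c$. Let $\Phi_E$ be the Poincar\'e map of
the section $t=0$.

\begin{lemm}
\label{lem:nonisolated}
For $E$ near $E_1$, in a fixed neighborhood of $y=0$, no iterate of
$\Phi_E$ has an isolated fixed point.
\end{lemm}
\begin{proof}
Take a thin layer, uniformly in $E$. On its section $\Phi_E$ is a monotone
twist map, say with positive twist. A torus $\Lambda_{c'}$ in the layer
cuts the section along circles that are permuted transitively. They are
essential. Otherwise $\Lambda_{c'}$ would bound a region inside the layer,
whereas both of its sides have volume bounded below, $c'$ being close to
$c$. By conservation of area each circle is invariant. By Birkhoff's
theorem we thus have a dense family of disjoint, uniformly Lipschitz,
invariant graphs. Passing to limits, every point lies on an invariant
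graph.

Suppose that $\Phi_E^q(m)=m+(2\pi p,0)$ in the universal cover, and let
$\Gamma$ be such a limit graph through $m=(x_0,y_0)$. Choose graphs
$\Gamma^-<\Gamma<\Gamma^+$ of the family passing close to $m$. By the twist
condition the induced circle maps are strictly ordered, and so are their
iterates. Hence for $x$ near $x_0$, the map $\Phi_E^q$ advances $x$ by less
than $2\pi p$ on $\Gamma^-$ and by more than $2\pi p$ on $\Gamma^+$. At
some point $(x,y)$ between them the advance is exactly $2\pi p$. This point
lies on an invariant graph, so it is fixed.
\end{proof}

\begin{prop}
\label{prop:kam}
Near $\Lambda_c$, the coordinates of lemma \ref{lem:nf} can be chosen so
that $K=g(y,E)$ exactly, with $g_{yy}\neq0$.
\end{prop}
\begin{proof}
Write $K=g+R$ and use $w=g_y$ as a variable in place of $y$. Let $D(g,s)$
be the complex domain where $|\operatorname{Im}x|$, $|\operatorname{Im}t|$,
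$|E-E_1|$ and $|w|$ are all less than $s$. Throughout the iteration
$|g_{yy}|^{\pm1}$ stays bounded and $r/2\leq s\leq r$, where $r$ is small.

Suppose that $|R|\leq\eps$ on $D(g,s)$, and put $\delta=\eps^{1/A}\leq
r^2$. Here $A$ is a large integer, and the exponents $C$ below do not
depend on it. Let $R_k(w,E)$ be the Fourier coefficients of $R$ in $(x,t)$,
and let $|k|=|k_1|+|k_2|$. Call $k$ \emph{resonant} if $k_1\neq0$,
$|k|\leq\delta^{-2}$, and $w_k=-k_2/k_1$ satisfies $|w_k|<s-\delta$. We
claim that for resonant $k$
\begin{equation}
\label{equ:claim}
|R_k(w_k,E)|\leq\delta^{-C}\eps^2e^{-|k|(s-\delta)},\qquad
|E-E_1|<s-\delta .
\end{equation}

Write $w_k=p/q$ with $q\leq\delta^{-2}$, and let $y_k(E)$ solve $g_y=w_k$.
Start at a point $(x,y,t)$ with $|\operatorname{Im}x|$ and
$|\operatorname{Im}t|$ less than $s-\delta$, and $|y-y_k|\leq\delta^5$.
Follow the flow for the real time $2\pi q$. The solution stays in
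$D(g,s-\delta/2)$, and by Cauchy's estimates it differs from the
unperturbed one by $O(\delta^{-C}\eps)$. By Rouch\'e's theorem there is
exactly one value $y=y(x,t,E)$ in this disc for which $x$ advances by
$2\pi p$. It is holomorphic, and $y-y_k=O(\delta^{-C}\eps)$. The change in
$y$ along this solution is
\begin{equation}
\label{equ:defect}
d(x,t,E)=-\int_0^{2\pi q}R_x(x+w_k\tau,\,y_k,\,t+\tau,\,E)\,d\tau
+O(\delta^{-C}\eps^2).
\end{equation}
For real $(t,E)$, the graph of $y(\cdot,t,E)$ is mapped onto the graph of
$y+d$. The map is exact, so $d(\cdot,t,E)$ has a real zero. This zero is a
periodic point. It is not isolated, by lemma \ref{lem:nonisolated}, and
nearby periodic points of the same period lie on the same graph. By
analyticity $d$ vanishes identically. Taking the $k$-th Fourier coefficient
in \eqref{equ:defect} proves \eqref{equ:claim}.

Put $\tilde R_k=R_k(w,E)-R_k(w_k,E)$ if $k$ is resonant, and
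$\tilde R_k=R_k$ otherwise. Define
\[ \chi=\sum_{0<|k|\leq\delta^{-2}}
\frac{\tilde R_k(w,E)}{i(k_1w+k_2)}\,e^{i(k_1x+k_2t)} . \]
The resonant terms are difference quotients, and the other divisors have
modulus at least $\delta$ for $|w|<s-2\delta$. Hence
$|\chi|\leq\delta^{-C}\eps$ on $D(g,s-2\delta)$. On the same domain, by
\eqref{equ:claim} and the exponential decay of the $R_k$,
\[ w\chi_x+\chi_t=R-R_0+O(\delta^{-C}\eps^2). \]
The real canonical transformation generated by $\chi$, with the appropriate
sign, preserves $t$ and $E$. It turns $K$ into $g_++R_+$, where
$g_+=g+R_0$ and
\[ |R_+|\leq\delta^{-C}\eps^2\leq\eps^{3/2}\quad\text{on }
D(g_+,s-5\delta), \]
provided that $A\geq2C$.

Fix such an $A$ and apply lemma \ref{lem:nf} with $N=2A+1$. For small $r$
we can start with $s=r$ and $\eps=r^{2A}$. The successive values of
$\delta$ then sum to $O(r^2)$. So do the changes in $g_{yy}$, and the
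$C^1$ distances of the transformations to the identity. The iteration
therefore converges on a domain containing a neighborhood of $\Lambda_c$.
\end{proof}

The tori of constant $(y,E)$ form an analytic Lagrangian fibration near
$\Lambda_c$. Those with irrational flow are dense, so the continuous
invariant map $I$ is a function of $(y,E)$. The nearby $\Lambda_{c'}$ have
constant rotation number $g_y$, so they are fibers, and they are dense. By
continuity, every fiber encloses the volume $v(I)$, and its canonical
cycles have actions $2\pi I_1$ and $2\pi I_2$. Thus $I$ is a system of
analytic action variables. Since the $V_{c'}$ are nested, a saturated
neighborhood of $\Lambda_c$ is the full preimage under $I$ of a
neighborhood of $c$. Let $\Omega$ be the union of these neighborhoods over
all admissible $c$. This proves the second point of theorem
\ref{theo:main}.

\subsection{The smooth integral and the entropy}

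Choose disjoint open discs $B_j$, with closures in $\Omega$ and with dense
union. Let $\chi_j$ be a smooth function that is positive and analytic in
$B_j$ and zero outside. It is not constant along the level curves of $f$,
so $d\chi_j\wedge df\neq0$ on a dense open subset of $B_j$. Each
$\chi_j\circ I$ is smooth on $M$, with compact support. If the numbers
$\eps_j>0$ decrease fast enough, then $F=\sum\eps_j\,\chi_j\circ I$
satisfies the third point.

Suppose now that the entropy is positive on $M_E$. By Katok's theorem, a
local section contains arbitrarily small closed topological discs $B$
bounded by arcs of the stable and unstable manifolds of a periodic orbit.
The map $I$ takes one value $c$ on these manifolds. It is not constant on
$B$, since its fibers are invariant and have zero volume. Say that $I_2$
has a maximum $u>c_2$ on $B$; the case of a minimum is symmetric. If $B$ is
small enough, the corresponding point of $\Delta_E$ is not on an axis.

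For admissible $c'\in\Delta_E$ with $c_2<c_2'<u$, the non-empty open set
$B\setminus V_{c'}$ is bounded by finitely many circles of $\Lambda_{c'}$.
They are transverse to the flow, hence essential in $\Lambda_{c'}$, and
they are parallel because they are disjoint. An innermost one bounds a disc
on one side of $\Lambda_{c'}$, so all of them represent the same canonical
cycle up to sign. By Stokes' formula the symplectic area of
$B\setminus V_{c'}$ is at least $2\pi\min(c_1',c_2')$. But as $c_2'$
increases to $u$, this set decreases to a subset of one fiber of $I$, whose
area is zero. This contradiction ends the proof of theorem
\ref{theo:main}. \qed

\section{Integrability from the spectrum}
\label{sec:spectrum}

\subsection{The converse of the Bohr-Sommerfeld conditions}

Let $P(h)$ be a classical self-adjoint $h$-pseudo-differential operator on
$\R^2$, under the usual assumptions of \cite{cv}. Suppose that its
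principal symbol $p$ is non-negative and that $(\{p<E_0\},p)$ is a well.
Let $\lambda_1(h)\leq\lambda_2(h)\leq\cdots$ be its lowest eigenvalues.

Let $\alpha=(\alpha_1,\alpha_2)$ be the frequencies at the minimum, and let
$k^1,k^2,\dots$ enumerate $\N^2$ by increasing values of $\alpha\cdot k$.
The harmonic approximation gives
$\lambda_j-\lambda_1=h\,\alpha\cdot k^j+o(h)$. If the well is non-resonant,
then by \cite{sjostrand,cv} there is a formal series $Q(I;h)$, with
$Q(I;0)$ equal to the Birkhoff normal form of $p$, such that for each fixed
$j$
\begin{equation}
\label{equ:BS}
\lambda_j(h)\sim Q\bigl(h(k^j_1+\tfrac12),\,h(k^j_2+\tfrac12);\,h\bigr).
\end{equation}

\begin{theo}
\label{theo:spectral}
Let $f:\Delta\to[0,E_0)$ be a twist function. Suppose that the lowest
eigenvalues of $P(h)$ obey Bohr-Sommerfeld conditions with principal part
$f$. By this we mean that \eqref{equ:BS} holds for each $j$, for some
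formal series $Q$ such that $Q(I;0)$ is the Taylor series of $f$, the $k^j$
being ordered by $\nabla f(0)\cdot k$. Then all the conclusions of theorem
\ref{theo:main} hold for $p$ on $\{p<E_0\}$.
\end{theo}
\begin{proof}
The sequence $\alpha\cdot k^j$ determines the function
\[ \sum_je^{-t\alpha\cdot k^j}=(1-e^{-t\alpha_1})^{-1}(1-e^{-t\alpha_2})^{-1}, \]
hence $\alpha$ up to order. So $\alpha=\nabla f(0)$ and the well is
non-resonant. The coefficient of $h^N$ in \eqref{equ:BS} is a polynomial in
$k$, known for all $k\in\N^2$. Its part of degree $N$ is the part of degree
$N$ of $Q(k;0)$; this is the observation of \cite{gpu}. The Birkhoff normal
form of $p$ is therefore the Taylor series of $f$, and theorem
\ref{theo:main} applies.
\end{proof}

\subsection{The example of quartic oscillators}

Consider
\[ P_0(h)=\sum_{j=1}^2\Bigl(-\frac{h^2}2\partial_{x_j}^2
+\frac{\alpha_j^2}2x_j^2+\beta_jx_j^4\Bigr),\qquad
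\alpha_j,\beta_j>0,\quad\alpha_1/\alpha_2\notin\mathbb Q . \]
In action variables its symbol is $f=f_1(I_1)+f_2(I_2)$. The frequency of
each oscillator has a positive derivative with respect to its energy, so
$f_j''>0$. Thus $\partial_1\nu<0<\partial_2\nu$ on the whole quadrant, and
$f$ is a twist function with $E_0=\infty$.

\begin{coro}
Let $P(h)$ be as above, with a principal symbol $p\geq0$ that is real
analytic and proper on $\R^4$, and whose only critical point is a
non-degenerate minimum. If $\lambda_j(P(h))=\lambda_j(P_0(h))+O(h^\infty)$
for each $j$, then $p$ is Liouville integrable on all of $\R^4$, with zero
topological entropy at every energy.
\end{coro}

\begin{rema}
Analyticity cannot be dropped. A small smooth perturbation supported away
from the minimum changes neither the normal form nor the expansions
\eqref{equ:BS}, and it can break a resonant torus and create a horseshoe.
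We do not know whether, in the analytic case, $\Omega$ is always the whole
interior of $\Delta$.
\end{rema}

\end{document}
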